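\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BCB}{\textsc{BCB}}

\title{An Approximation Scheme for the Budgeted Common Basis Problem in General Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been known since the 1970s that a minimum-weight common basis of two matroids can be found in polynomial time. With two or more linear objectives the problem becomes \textbf{NP}-hard, and one asks for a common basis that nearly meets a budget on each objective. Approximation schemes are known for the bases of one matroid, for common independent sets, and, by a randomized algebraic method, for the common bases of two represented matroids. For the common bases of two general matroids the best known approach was to minimize a weighted sum of the objectives. With $d$ objectives this can exceed a budget by a factor of $d$.

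We give a deterministic approximation scheme for arbitrary matroids accessed through independence oracles. If some common basis meets $d$ budgets on nonnegative lengths, the scheme finds a common basis that exceeds each budget by a factor of at most $1+\eps$. On $n$ elements it takes $n^{\mathrm{poly}(d/\eps)}$ times a polynomial in the input size. For fixed $d$ we obtain approximate Pareto sets and a PTAS for the min-max common basis problem. No fully polynomial scheme exists, even for $d=2$.
\end{abstract}

\section{Introduction}

In the \textsc{Budgeted Common Basis} problem (\BCB) we are given two matroids on the same ground set and $d$ nonnegative length functions, each with a budget. We look for a common basis of the matroids that meets all budgets. Common bases model bipartite perfect matchings, arborescences, packings of arborescences and many other structures, so \BCB\ is the multi-objective version of all these problems at once. For $d=1$ it is weighted matroid intersection, which is solvable in polynomial time \cite{Edm70,Fra81}. For $d=2$ it is \textbf{NP}-complete already for spanning trees \cite{GZ10}. The usual goal is therefore a \emph{multi-criteria approximation scheme}, which may exceed every budget by a factor of $1+\eps$. Papadimitriou and Yannakakis \cite{PY00} showed that this is the subroutine needed to approximate the Pareto set.

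Such schemes exist for the problems on either side of \BCB. For the bases of a single matroid they were obtained by Ravi and Goemans \cite{RG96} with two objectives, and by Grandoni, Ravi, Singh and Zenklusen \cite{GRSZ14} with any constant number. Efficient schemes for all variants with one matroid and one linear constraint appeared recently \cite{DSS26}. For maximum-weight common \emph{independent sets} there are schemes with one budget \cite{BBGS11,DKS23} and with constantly many \cite{CVZ11}. The algorithms for two matroids discard elements in order to patch solutions together, and hence do not return a basis. Grandoni and Zenklusen \cite{GZ10} include common bases in their list of budgeted problems and point out that the results of \cite{BBGS11} do not extend to them. Insisting on a basis can change the complexity of a problem. For submodular maximization over two matroids, a constant factor is achievable if a few elements may be missing, whereas common bases are conditionally hard to approximate within an almost logarithmic factor \cite{CRSVZ26}.

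\paragraph*{Approximating \BCB.}
Two methods are available. The first rounds the lengths and then solves an \emph{exact} problem, which asks for a common basis of prescribed weight \cite{PY00}. For matroids represented by matrices the exact problem has a randomized pseudo-polynomial algorithm \cite{CGM92}, and this gives a randomized scheme. The exact problem contains \textsc{Exact Matching}, whose derandomization is under active study \cite{Du26,Goe26}. No progress in that direction can help for general matroids, where the exact problem requires superpolynomially many oracle queries \cite{DKS24,HIMOS24}.

The second method minimizes a weighted sum of the lengths, as in \cite{MRS98}. It works for all matroids, but it only reaches the boundary of the convex hull of the length vectors. It exceeds the budgets by a factor of up to $d$, or by factors $1+\gamma$ and $1+1/\gamma$ when $d=2$. For the special case of disjoint paths, cycle cancelling gives the factors $1+\eps$ and $2+\eps$ \cite{GLSL15}. For general matroids we know of no earlier algorithm that beats the factor $2$ in both of two objectives.

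\paragraph*{Our contribution.}
We show that \BCB\ has an approximation scheme for all matroids. The problem is the following.

\medskip
\noindent
\begin{tabular}{@{\hspace{\parindent}}lp{0.8\textwidth}}
\multicolumn{2}{@{\hspace{\parindent}}l}{\textsc{Budgeted Common Basis} (\BCB)}\\
\textbf{Input:} & Matroids $M_1,M_2$ on an $n$-element set $E$, given by independence oracles; lengths $\ell_1,\dots,\ell_d\colon E\to\Q_{\ge0}$; budgets $L_1,\dots,L_d\in\Q_{\ge0}$.\\
\textbf{Task:} & Find a common basis $B$ of $M_1$ and $M_2$ with $\ell_i(B)\le L_i$ for all $i$.
\end{tabular}
\medskip

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an instance of \BCB\ and $\eps\in(0,1]$, either outputs a common basis $B$ with $\ell_i(B)\le(1+\eps)L_i$ for all $i$, or correctly reports that no common basis meets all budgets. Its running time is $n^{O(d^8/\eps^7)}$ times a polynomial in the input size.
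\end{theorem}

The output is always a basis of both matroids; only the budgets are relaxed. If the budgets can be met after relaxation but not before, either answer is allowed. In Section~\ref{sec:cons} we derive approximate Pareto sets, a PTAS for the min-max problem, an additive scheme for exact matroid intersection, and a quasi-polynomial scheme for minimum-norm common bases. We also note that $2^{\Omega(1/\eps)}$ oracle queries are necessary for $d=2$. Thus \BCB\ has a polynomial-time approximation scheme but no fully polynomial one.

Our plan comes from the approximation algorithm of D\"urr, El Maalouly and Wulf \cite{DEW23} for \textsc{Exact Matching} in bipartite graphs. Either a small modification helps, or the instance is rigid, and in a rigid instance a small guess followed by a minimum-weight computation is enough. We first compute a common independent set that nearly meets the budgets and misses only a constant number of elements. If it can be repaired cheaply, we are done. If it cannot, an optimal dual solution cuts the ground set into thin slices whose boundaries contain few elements of a feasible solution.

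In a graph, knowing the edges that cross a cut separates the two sides. In a general matroid it does not: whether a choice inside a slice is valid may depend on the whole unknown solution outside. Our main new observation is that the \emph{minimum-weight} valid choice is nevertheless determined by a constant number of elements. We can therefore fix entire slices, which accounts for a constant fraction of the length of the solution, and repeat a constant number of times.

\section{Preliminaries}

\subsection{Definitions and notations}
We assume $n\ge2$. For a function $w$ on $E$, a set $X$ and a vector $x$ we write $w(X)=\sum_{e\in X}w(e)$ and $w(x)=\sum_e w(e)x_e$. We let $a_+=\max\{a,0\}$, and we call $\ell=\ell_1+\dots+\ell_d$ the \emph{total length}. Contraction and restriction are denoted by $M/C$ and $M|S$.

A weight function is \emph{generic} if distinct sets have distinct weights. Let $E=\{e_1,\dots,e_n\}$, and let $w$ be rational with common denominator $g$. The \emph{generic refinement} of $w$ is $\hat w(e_i)=2^{n+1}g\,w(e_i)+2^i$. It is generic, and $\hat w(X)\le\hat w(Y)$ implies $w(X)\le w(Y)$.

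\begin{definition}[State]
A \emph{state} is a pair $(F,U)$ of disjoint subsets of $E$, the \emph{fixed} and the \emph{undecided} elements. A common basis $B$ of $M_1$ and $M_2$ is \emph{consistent} with the state if $F\subseteq B\subseteq F\cup U$. For $j=1,2$ we let $N_j=(M_j/F)|U$ and denote its rank function by $r_j$.
\end{definition}

Suppose that a consistent common basis exists. Then $N_1$ and $N_2$ have the same rank $r$, and the consistent common bases are exactly the sets $F\cup X$, where $X$ is a common basis of $N_1$ and $N_2$.

\begin{definition}[Splitting]
Let $X_0$ be a common basis of $N_1$ and $N_2$, and let $u\colon U\to\Q$. A \emph{splitting of $u$ for $X_0$} is a decomposition $u=u_1+u_2$ such that $X_0$ is a basis of $N_j$ of minimum $u_j$-weight for $j=1,2$.
\end{definition}

\begin{definition}[Levels]
Let $u\ge0$, and let $u=u_1+u_2$ be a splitting for $X_0$. Let $s_0<\dots<s_p$ be the distinct numbers among the values $u_1(e)$ and $-u_2(e)$, $e\in U$. For $0\le k<p$, \emph{level} $k$ has \emph{width} $\omega_k=s_{k+1}-s_k$ and consists of the sets
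\[
A_k=\{e: u_1(e)\le s_k\},\qquad
Z_k=\{e: -u_2(e)\le s_k<u_1(e)\},\qquad
D_k=\{e: s_k<-u_2(e)\}.
\]
\end{definition}

It helps to picture $e$ as the interval $[-u_2(e),u_1(e))$ of length $u(e)$. Then $A_k$, $Z_k$ and $D_k$ contain the intervals that lie below $s_k$, cross $s_k$, and lie above $s_k$.

\subsection{Observations on the levels}
The first observation is immediate from the definition and from $u\ge0$.

\begin{observation}\label{obs:levels}
There are fewer than $2n$ levels. The sets $A_k,Z_k,D_k$ partition $U$. As $k$ increases, $A_k$ grows and $D_k$ shrinks. Every $X\subseteq U$ satisfies $u(X)=\sum_k\omega_k|X\cap Z_k|$.
\end{observation}

The second says that a common basis which rarely crosses a level nearly spans both of its sides.

\begin{observation}\label{obs:defect}
Let $b_k=|X_0\cap Z_k|$. Then $b_k=r-r_1(A_k)-r_2(D_k)$, and every common basis $X$ of $N_1$ and $N_2$ satisfies
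\[
|X\cap Z_k|=b_k+\bigl(r_1(A_k)-|X\cap A_k|\bigr)+\bigl(r_2(D_k)-|X\cap D_k|\bigr).
\]
All three terms on the right are nonnegative.
\end{observation}
\begin{proof}
A minimum-weight basis of a matroid contains a basis of every lower level set of the weight function. Hence $|X_0\cap A_k|=r_1(A_k)$ and $|X_0\cap D_k|=r_2(D_k)$, which gives the formula for $b_k$. The second equation follows from $|X|=r$, and nonnegativity follows from the independence of $X$.
\end{proof}

\subsection{Previous ideas}
The algorithm of \cite{DEW23} improves a perfect matching along alternating cycles with few red edges. When it gets stuck, it tries every red edge $e$ and computes the perfect matching through $e$ with the fewest red edges. The analysis shows that the absence of small improvements makes one of these matchings good. We keep this dichotomy, but both of its halves have to be rebuilt for matroids. For this we use two classical results.

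\begin{proposition}[Frank \cite{Fra81}]\label{prop:split}
Let two matroids with a common basis and rational weights be given. Every minimum-weight common basis has a splitting of the weights. A minimum-weight common basis and a splitting for it can be computed in polynomial time.
\end{proposition}

\begin{proposition}[Edmonds \cite{Edm70}; Gr\"otschel, Lov\'asz and Schrijver \cite{GLS88}]\label{prop:poly}
The convex hull of the common bases of two matroids $N_1,N_2$ of rank $r$ is
\[
P(N_1,N_2)=\{x\in\R^U_{\ge0}: x(U)=r,\ x(A)\le r_j(A)\text{ for all }A\subseteq U\text{ and }j=1,2\}.
\]
Given further explicit linear inequalities, one can in polynomial time find a vertex of the resulting polytope or decide that it is empty. Submodular functions can be minimized in polynomial time.
\end{proposition}

\subsection{Assumptions}\label{sec:assume}
\begin{claim}
We may assume that $L_i=1$ for all $i$ and that $1/\eps$ is an integer.
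\end{claim}
\begin{proof}
If $L_i=0$, we delete all elements with $\ell_i(e)>0$. If this lowers the rank of either matroid, the instance is infeasible. Otherwise we replace $\ell_i$ by the zero function and $L_i$ by $1$. If $L_i>0$, we divide $\ell_i$ and $L_i$ by $L_i$. Finally we replace $\eps$ by $1/\lceil1/\eps\rceil\ge\eps/2$.
\end{proof}

We fix the following parameters, which depend only on $d$ and $\eps$:
\[
h=\frac{44d^2}{\eps},\qquad t=\frac{8dh}{\eps},\qquad
\mu=\frac{\eps^4}{800d^3},\qquad m=\frac d\mu+1,\qquad \nu=\frac{8d}{\eps}+1 .
\]

\section{A $(1+\eps)$-approximation of Budgeted Common Basis}

This section proves Theorem~\ref{thm:main}. The algorithm searches a tree of states of constant depth. We first describe what it does at one state.

A state $(F,U)$ is \emph{admissible} if it has a consistent common basis and the polytope
\begin{equation}\label{eq:lp}
\{x\in P(N_1,N_2): \ell_i(F)+\ell_i(x)\le 1+\eps/2\text{ for all }i\}
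\end{equation}
is nonempty. This can be tested in polynomial time. A point of \eqref{eq:lp} can be rounded at the price of a constant number of missing elements, as we prove in Section~\ref{sec:near}.

\begin{lemma}\label{lem:near}
For an admissible state one can compute in polynomial time a common independent set $I$ of $N_1$ and $N_2$ with $|I|\ge r-h$ and $\ell_i(F\cup I)\le1+3\eps/4$ for all $i$.
\end{lemma}

We call $I$ the \emph{near-basis}. To repair it, we put $u(e)=0$ for $e\in I$ and $u(e)=\ell(e)$ for $e\in U\sm I$. We compute a common basis $X_0$ of $N_1$ and $N_2$ of minimum $u$-weight, together with a splitting. If $u(X_0)\le\eps/4$, we output $F\cup X_0$. Otherwise the state is \emph{rigid}, and we use the levels of this splitting to branch.

\begin{definition}[Slicing]
A \emph{slicing} is a sequence of levels $k_1\le k_1'<k_2\le k_2'<\dots<k_q\le k_q'$ with $q\le m$. Its \emph{boundary} is $Z=\bigcup_{a=1}^q(Z_{k_a}\cup Z_{k_a'})$, and its \emph{slices} are the sets $S_a=D_{k_a}\cap A_{k_a'}$.
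\end{definition}

An element of $S_a$ lies in $D_k$ for all $k\le k_a$ and in $A_k$ for all $k\ge k_a'$. Hence $Z,S_1,\dots,S_q$ are pairwise disjoint.

For $y\in\{1,\dots,\nu\}^d$, let $w_y$ be the generic refinement of $\sum_iy_i\ell_i$.

\begin{definition}[Candidate]
Let $k\le k'$ be levels and $S=D_k\cap A_{k'}$. Choose $y\in\{1,\dots,\nu\}^d$, a set $T\subseteq S$ with $|T|\le6t$, and subsets $T_0,T_1,T_2\subseteq T$. Suppose that the matroids
\begin{equation}\label{eq:minors}
\bigl(N_1/(A_k\cup T_1)\bigr)\big|(S\sm T)\qquad\text{and}\qquad
\bigl(N_2/(D_{k'}\cup T_2)\bigr)\big|(S\sm T)
\end{equation}
have a common basis, and let $Y'$ be the one of minimum $w_y$-weight. Then $T_0\cup Y'$ is a \emph{candidate} for the pair $(k,k')$.
\end{definition}

\begin{definition}[Child]
Let $(F,U)$ be rigid. Choose a slicing, a set $Z^*\subseteq Z$ with $|Z^*|\le2tm$, and a candidate $Y_a$ for each pair $(k_a,k_a')$. Then
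\[
\bigl(F\cup Z^*\cup Y_1\cup\dots\cup Y_q,\ \ U\sm(Z\cup S_1\cup\dots\cup S_q)\bigr)
\]
is a \emph{child} of $(F,U)$.
\end{definition}

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1.} Explore the state $(\emptyset,E)$ at depth $0$. If the search ends without an output, output $\bot$. A state $(F,U)$ is explored as follows.
\begin{enumerate}
\item If the state is not admissible, return.
\item Compute the near-basis $I$, the weights $u$, and the common basis $X_0$ with its splitting.
\item If $u(X_0)\le\eps/4$, output $F\cup X_0$ and stop the whole search.
\item Otherwise, if the current depth is less than $8d/\eps$, explore every child of $(F,U)$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{lemma}\label{lem:sound}
Algorithm~1 runs within the time bound of Theorem~\ref{thm:main}. Its output is $\bot$ or a common basis $B$ with $\ell_i(B)\le1+\eps$ for all $i$.
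\end{lemma}
\begin{proof}
A set returned in Step~3 is a common basis, and
\[
\ell_i(F\cup X_0)\le\ell_i(F\cup I)+\ell(X_0\sm I)\le1+3\eps/4+u(X_0)\le1+\eps .
\]
A pair of levels has at most $\nu^d(n+1)^{6t}8^{6t}=n^{O(t)}$ candidates, each computed by one weighted matroid intersection. There are $n^{O(m)}$ slicings and $n^{O(tm)}$ choices of $Z^*$. So a state has $n^{O(tm)}$ children. We have $t=O(d^3/\eps^2)$ and $m=O(d^4/\eps^4)$, and the depth is at most $8d/\eps$. Hence the search visits $n^{O(d^8/\eps^7)}$ states. All computations use minors of the input matroids and numbers of polynomial size.
\end{proof}

It remains to show that the output is not $\bot$ on a feasible instance. From now on, fix a common basis $B^*$ with $\ell_i(B^*)\le1$ for all $i$, so that $\ell(B^*)\le d$. The fixed elements will in general not belong to $B^*$. We measure the resulting damage by
\[
\Phi(B)=\sum_{i=1}^d\bigl(\ell_i(B)-1\bigr)_+^2 .
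\]

\begin{definition}[Promising state]
A state $(F,U)$ is \emph{promising} if it has a consistent common basis $B$, called a \emph{witness}, such that
\[
B\cap U=B^*\cap U\qquad\text{and}\qquad \Phi(B)\le\frac{\eps^2}{4d}\,\ell(B^*\sm U).
\]
\end{definition}

A witness satisfies $\Phi(B)\le\eps^2/4$, and hence $\ell_i(B)\le1+\eps/2$ for all $i$. So the incidence vector of $B\cap U$ lies in \eqref{eq:lp}, and promising states are admissible. Our main lemma says that rigidity leads to progress.

\begin{lemma}\label{lem:main}
A promising rigid state $(F,U)$ has a promising child $(F',U')$ with
$\ell(B^*\cap U')\le\ell(B^*\cap U)-\eps/8$.
\end{lemma}

\subsection{Overview of the main proof}
To prove Lemma~\ref{lem:main} we modify the witness until it agrees with one of the children. The modifications take place in a slicing with three properties.

\begin{definition}[Good slicing]
A slicing is \emph{good} if the following conditions hold.
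\begin{enumerate}
\item $|B^*\cap Z_k|\le t$ for every level $k$ of the slicing.
\item $\ell(B^*\cap S_a)\le\mu$ for every slice $S_a$.
\item $\ell\bigl(B^*\cap(Z\cup S_1\cup\dots\cup S_q)\bigr)\ge\eps/8$.
\end{enumerate}
\end{definition}

After constructing the near-basis in Section~\ref{sec:near}, we show in Section~\ref{sec:slicing} that a good slicing exists. We then visit the slices one at a time and replace the part of the witness in each by the lightest valid alternative. By Condition~1 this alternative is a candidate (Section~\ref{sec:cand}). By Condition~2 the weights can be chosen so that $\Phi$ grows slowly (Section~\ref{sec:weights}). Condition~3 provides the progress. Section~\ref{sec:finish} puts these steps together.

\subsection{Obtaining a near-basis}\label{sec:near}
The proof combines two familiar techniques: counting tight constraints at a vertex, as in \cite{GZ10,GRSZ14}, and cutting alternating paths into short pieces, as in \cite{BBGS11,CVZ11}.

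\begin{proof}[Proof of Lemma~\ref{lem:near}]
Compute a vertex $x$ of \eqref{eq:lp} and delete all elements with $x_e=0$. The point $x$ is still a vertex, and $\ell(x)\le2d$.

\emph{Blocks.} A set $A$ is \emph{tight} in $N_j$ if $x(A)=r_j(A)$. Tight sets are closed under union and intersection, and the whole ground set is tight. Using submodular minimization, compute for each $j$ a maximal chain of tight sets. We call the differences of consecutive members \emph{blocks}. By maximality, every tight set of $N_j$ is a union of blocks of $N_j$. The $x$-value of a block is a positive integer. Consequently the singleton blocks are precisely the elements with $x_e=1$, and a block of size two has $x$-value $1$.

A set that contains at most one element from each block of $N_j$ is independent in $N_j$. Indeed, if $C$ is a member of the chain and $e$ lies in the next block, then $r_j(C\cup\{e\})\ge x(C)+x_e>r_j(C)$.

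Let $V$ be the set of fractional elements. Let $\beta$ be the number of blocks inside $V$, counted over both chains. We claim that $|V|\le\beta+d$. Otherwise there is a nonzero vector $z$ supported on $V$ that sums to zero on every block and satisfies $\ell_i(z)=0$ for all $i$. Then $x$ can be moved slightly in both directions $\pm z$, which is impossible at a vertex.

Summing $|W|-2$ over the $\beta$ blocks $W$ therefore gives $2|V|-2\beta\le2d$. A block with $|W|\ge3$ satisfies $|W|\le3(|W|-2)$. So such blocks contain at most $6d$ elements in total. We remove these elements.

\emph{Short components.} Form a multigraph on the remaining elements of $V$. It has one edge for each block of size two both of whose elements remain. Every vertex has at most one edge from each matroid, so the components are paths and even cycles. The \emph{mass} of a component $K$ is $\sum_{e\in K}\ell(e)x_e$.

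Let $\delta=\eps/(4d)$. Open each cycle of mass greater than $\delta$ by removing one element. Then scan each path, and remove an element whenever including it would raise the mass of the current piece above $\delta$. Each of the two steps removes at most $\ell(x)/\delta\le8d^2/\eps$ elements. Afterwards every component has mass at most $\delta$. The set $Q$ of all removed elements satisfies
\[
|Q|\le6d+16d^2/\eps\le h/2 .
\]
Every path component, including a single vertex, has two ends at which the partner in a block has been removed. An element of $Q$ is responsible for at most two such ends. Hence there are at most $|Q|$ path components.

\emph{Rounding.} Let $K^0$ and $K^1$ be the colour classes of a component $K$, one of which may be empty. The values of adjacent elements add up to $1$. So $x$ has some value $\alpha_K$ on $K^0$ and the value $1-\alpha_K$ on $K^1$. Consider the polytope of all vectors $\alpha'$ with entries in $[0,1]$ such that, for all $i$,
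\[
\sum_K\bigl(\alpha'_K\ell_i(K^0)+(1-\alpha'_K)\ell_i(K^1)\bigr)\le
\sum_K\bigl(\alpha_K\ell_i(K^0)+(1-\alpha_K)\ell_i(K^1)\bigr).
\]
It contains $\alpha$. Compute a vertex $\alpha'$; it has at most $d$ fractional entries. Select $K^0$ if $\alpha'_K=1$ and $K^1$ if $\alpha'_K=0$. In each remaining component select the class of smaller total length. That length is at most the mass of the component, and hence at most $\delta$.

Let $I$ consist of the selected classes and all elements with $x_e=1$. It contains at most one element of every block, so it is independent in both matroids. Moreover $\ell_i(I)\le\ell_i(x)+d\delta=\ell_i(x)+\eps/4$. Finally, a selected class has size $x(K)$ if $K$ is a cycle and size at least $x(K)-1$ if $K$ is a path. Thus $|I|\ge r-x(Q)-|Q|\ge r-h$.
\end{proof}

\subsection{Obtaining a good slicing}\label{sec:slicing}
The near-basis misses few elements, so no single level can account for much of the cost of repairing it. If the repair is expensive, the levels must therefore have large total width, and $B^*$ cannot cross all of them often.

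\begin{lemma}\label{lem:slicing}
Every promising rigid state has a good slicing.
\end{lemma}
\begin{proof}
Let $X=B^*\cap U$. Since the state is promising, $X$ is a common basis of $N_1$ and $N_2$. We have $u(X)\le\ell(X)\le d$.

As $u$ vanishes on $I$, the set $I$ is disjoint from every $Z_k$. Hence $r-h\le|I|\le r_1(A_k)+r_2(D_k)$, and Observation~\ref{obs:defect} gives $b_k\le h$.

Call level $k$ \emph{thin} if $|X\cap Z_k|\le t$. By Observation~\ref{obs:levels}, the other levels have total width at most $u(X)/t\le d/t$. The state is rigid, so $\sum_k\omega_kb_k=u(X_0)>\eps/4$. Using $|X\cap Z_k|\ge b_k$ we obtain
\begin{equation}\label{eq:thin}
\sum_{k\text{ thin}}\omega_k|X\cap Z_k|\ \ge\ \sum_{k\text{ thin}}\omega_kb_k\ \ge\ \frac\eps4-\frac{hd}{t}\ =\ \frac\eps8 .
\end{equation}

The function $k\mapsto\ell(X\cap A_k)$ is nondecreasing and takes values in $[0,d]$. Group the thin levels according to the value of $\lfloor\ell(X\cap A_k)/\mu\rfloor$. There are at most $m$ nonempty groups, and they occupy disjoint intervals of levels. Let $k_a$ and $k_a'$ be the first and the last level of the $a$-th group. This defines a slicing that satisfies Condition~1. Condition~2 holds because $S_a\subseteq A_{k_a'}\sm A_{k_a}$.

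For Condition~3, let $k$ be a thin level in the $a$-th group and let $e\in Z_k$. By monotonicity, $e\notin A_{k_a}$ and $e\notin D_{k_a'}$. Hence $e\in Z_{k_a}\cup Z_{k_a'}\cup S_a$. So the set $W=Z\cup S_1\cup\dots\cup S_q$ contains $Z_k$ for every thin $k$. Observation~\ref{obs:levels} and \eqref{eq:thin} now give $\ell(X\cap W)\ge u(X\cap W)\ge\eps/8$.
\end{proof}

\subsection{Showing that the lightest replacement is a candidate}\label{sec:cand}
Let $X$ be a common basis of $N_1$ and $N_2$, and let $S\subseteq U$. A set $Y\subseteq S$ is a \emph{replacement} for $X$ in $S$ if $(X\sm S)\cup Y$ is again a common basis. In particular $X\cap S$ is a replacement. The family of replacements depends on $X\sm S$, which the algorithm does not know. The next lemma shows that it can list the lightest one all the same.

\begin{lemma}\label{lem:cand}
Let $k\le k'$ be levels, $S=D_k\cap A_{k'}$, and $y\in\{1,\dots,\nu\}^d$. Let $X$ be a common basis of $N_1$ and $N_2$ with $|X\cap Z_k|\le t$ and $|X\cap Z_{k'}|\le t$. Then the replacement $Y$ for $X$ in $S$ of minimum $w_y$-weight is a candidate for $(k,k')$.
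\end{lemma}
\begin{proof}
Let $R=X\sm S$. The replacements are exactly the common bases of $(N_1/R)|S$ and $(N_2/R)|S$. By Proposition~\ref{prop:split} there is a splitting $w_y=w_1+w_2$ on $S$ such that $Y$ is a basis of $(N_j/R)|S$ of minimum $w_j$-weight for $j=1,2$. We compare these two matroids with
\[
K_1=(N_1/A_k)|S\qquad\text{and}\qquad K_2=(N_2/D_{k'})|S,
\]
which do not depend on $X$.

\emph{Step 1: $K_j$ has a basis $G_j$ of minimum $w_j$-weight with $|G_j\,\triangle\,Y|\le3t$.}
Consider $j=1$. Order $S$ by nondecreasing $w_1$, placing the elements of $Y$ first among those of equal weight. For a set $C\subseteq U\sm S$, let $G(C)$ be the greedy basis of $(N_1/C)|S$ for this order. It consists of the elements of $S$ that are not spanned in $N_1$ by $C$ together with their predecessors, and it has minimum $w_1$-weight. This description shows that
\begin{equation}\label{eq:greedy}
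C\subseteq C'\quad\Longrightarrow\quad G(C')\subseteq G(C).
\end{equation}
Since $Y$ has minimum weight, each $e\in S\sm Y$ is spanned in $N_1/R$ by the elements of $Y$ of weight at most $w_1(e)$. All of these precede $e$. Hence $G(R)\subseteq Y$, and as both sets are bases, $G(R)=Y$.

Put $G_1=G(A_k)$ and $C_0=X\cap A_k$. The set $C_0$ is contained in both $R$ and $A_k$. So by \eqref{eq:greedy}, $G(C_0)$ contains both $Y$ and $G_1$. We show that it is not much larger than either. Since $C_0$ is independent, $|G(C_0)|=r_1(C_0\cup S)-|C_0|$. Also $|G_1|=r_1(A_k\cup S)-r_1(A_k)$. By Observation~\ref{obs:defect},
\[
|G(C_0)|-|G_1|\le r_1(A_k)-|X\cap A_k|\le t .
\]
Next, $C_0\cup S\subseteq A_{k'}$ and $A_{k'}\sm(A_k\cup S)\subseteq Z_k$. Using $|Y|=|X\cap S|$ and Observation~\ref{obs:defect} again,
\begin{align*}
|G(C_0)|-|Y|&\le r_1(A_{k'})-|X\cap A_k|-|X\cap S|\\
&\le\bigl(r_1(A_{k'})-|X\cap A_{k'}|\bigr)+|X\cap Z_k|\ \le\ 2t .
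\end{align*}
Therefore $|G_1\,\triangle\,Y|\le3t$. The case $j=2$ is symmetric: replace $A_k,A_{k'},Z_k$ by $D_{k'},D_k,Z_{k'}$.

\emph{Step 2: removing the differences.}
Let $T=(G_1\,\triangle\,Y)\cup(G_2\,\triangle\,Y)$, so that $|T|\le6t$. Put $T_0=Y\cap T$ and $T_j=G_j\cap T$ for $j=1,2$. Outside $T$ the three sets coincide:
\[
Y':=Y\sm T=G_1\sm T=G_2\sm T .
\]
The matroids in \eqref{eq:minors} are $(K_j/T_j)|(S\sm T)$ for $j=1,2$. Since $G_j=Y'\cup T_j$ is a basis of $K_j$, the set $Y'$ is a basis of both.

Let $Y''$ be any common basis of these two matroids. Then $Y''\cup T_j$ is a basis of $K_j$, so $w_j(Y'')\ge w_j(Y')$ by the minimality of $G_j$. Adding the two inequalities gives $w_y(Y'')\ge w_y(Y')$. As $w_y$ is generic, $Y'$ is the unique common basis of minimum weight. Hence $Y=T_0\cup Y'$ is a candidate.
\end{proof}

Note that the splitting of $w_y$ is used only in the proof. The algorithm finds $Y$ by trying all choices of $T,T_0,T_1,T_2$.

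\subsection{Choosing weights that protect the budgets}\label{sec:weights}
A replacement may increase some of the lengths. We give more weight to the lengths that currently exceed their budgets, in the manner of Blackwell's approachability argument \cite{Bla56}.

\begin{lemma}\label{lem:weights}
Let $B,S\subseteq E$ satisfy $\Phi(B)\le\eps^2/4$ and $\ell(B\cap S)\le\mu$. There is $y\in\{1,\dots,\nu\}^d$ such that every $Y\subseteq S$ with $w_y(Y)\le w_y(B\cap S)$ satisfies
\[
\Phi\bigl((B\sm S)\cup Y\bigr)\le\Phi(B)+\frac{\eps^2}{4d}\,\ell(B\cap S).
\]
\end{lemma}
\begin{proof}
Let $\lambda=\ell(B\cap S)$, $\kappa=\eps^2/(16d)$ and $\pi_i=(\ell_i(B)-1)_+\le\eps/2$. Put $y_i=\lfloor\pi_i/\kappa\rfloor+1$. Then $1\le y_i\le\nu$ and $0\le\kappa y_i-\pi_i\le\kappa$.

Let $\Delta_i=\ell_i(Y)-\ell_i(B\cap S)$. The assumption on $Y$ gives $\sum_iy_i\Delta_i\le0$. Since $-\Delta_i\le\ell_i(B\cap S)$, we get
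\[
\sum_i\pi_i\Delta_i=\kappa\sum_iy_i\Delta_i-\sum_i(\kappa y_i-\pi_i)\Delta_i\le\kappa\lambda .
\]
Moreover $\ell(Y)\le\sum_iy_i\ell_i(Y)\le\sum_iy_i\ell_i(B\cap S)\le\nu\lambda$. As $\nu+1\le10d/\eps$ and $\lambda\le\mu$,
\[
\sum_i\Delta_i^2\le(\ell(Y)+\lambda)^2\le\frac{100d^2}{\eps^2}\,\mu\lambda=\frac{\eps^2}{8d}\,\lambda .
\]
Finally, $(a+b)_+^2\le(a_++b)^2$ for all real $a$ and $b$. Hence
\[
\Phi\bigl((B\sm S)\cup Y\bigr)\le\sum_i(\pi_i+\Delta_i)^2\le\Phi(B)+2\kappa\lambda+\frac{\eps^2}{8d}\,\lambda=\Phi(B)+\frac{\eps^2}{4d}\,\lambda .\qedhere
\]
\end{proof}

\subsection{Constructing a promising child}\label{sec:finish}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $B_0$ be a witness, and take a good slicing from Lemma~\ref{lem:slicing}. Put $U_a=U\sm(S_1\cup\dots\cup S_a)$. We construct common bases $B_1,\dots,B_q$ consistent with $(F,U)$ such that
\begin{equation}\label{eq:inv}
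B_a\cap U_a=B^*\cap U_a\qquad\text{and}\qquad\Phi(B_a)\le\frac{\eps^2}{4d}\,\ell(B^*\sm U_a).
\end{equation}
For $a=0$ this is the definition of a witness.

Suppose that $B_{a-1}$ has been constructed. The sets $Z$ and $S_a$ are contained in $U_{a-1}$, so $B_{a-1}$ agrees with $B^*$ on both. By \eqref{eq:inv} and Condition~2, Lemma~\ref{lem:weights} applies to $B_{a-1}$ and $S_a$ and yields a vector $y$. Let $Y_a$ be the replacement for $B_{a-1}\cap U$ in $S_a$ of minimum $w_y$-weight, and let $B_a=(B_{a-1}\sm S_a)\cup Y_a$. Since $B_{a-1}\cap S_a$ is itself a replacement, Lemma~\ref{lem:weights} shows that $B_a$ satisfies \eqref{eq:inv}. By Condition~1 and Lemma~\ref{lem:cand}, $Y_a$ is a candidate for $(k_a,k_a')$.

Let $Z^*=B^*\cap Z$. By Condition~1 it has at most $2tm$ elements. So the slicing, the set $Z^*$ and the sets $Y_1,\dots,Y_q$ define a child $(F',U')$ with $U'=U_q\sm Z$. The basis $B_q$ is consistent with this child, and by \eqref{eq:inv} it is a witness for it. Condition~3 gives $\ell(B^*\cap U')\le\ell(B^*\cap U)-\eps/8$.
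\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:sound} it suffices to show that the output is not $\bot$ when $B^*$ exists. Suppose that it is. Then every admissible state visited by the algorithm is rigid. The state $(\emptyset,E)$ is promising, with witness $B^*$. By Lemma~\ref{lem:main} and induction, the algorithm visits at each depth $i\le8d/\eps$ a promising state $(F,U)$ with $\ell(B^*\cap U)\le d-i\eps/8$. At depth $8d/\eps$ this length is zero. One more application of Lemma~\ref{lem:main} produces a set of negative length, a contradiction.
\end{proof}

\section{Consequences and a lower bound}\label{sec:cons}
In the three corollaries, $M_1$ and $M_2$ are arbitrary matroids of rank $\rho$ that are given by independence oracles and have a common basis. All algorithms are deterministic.

\begin{corollary}[Pareto sets]
For fixed $d$ and $\eps$, one can compute in polynomial time a family $\mathcal P$ of common bases with the following property. For every common basis $B$ there is $B'\in\mathcal P$ with $\ell_i(B')\le(1+\eps)\ell_i(B)$ for all $i$. In particular, minimizing $\max_i\ell_i(B)$ over common bases admits a PTAS.
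\end{corollary}
\begin{proof}
We use the grid argument of \cite{PY00}. The value $\ell_i(B)$ lies between $\ell_i(e)$ and $n\ell_i(e)$, where $e$ is the longest element of $B$ under $\ell_i$. Let each $L_i$ range over $0$ and the numbers $\ell_i(e)(1+\eps/3)^j$ with $e\in E$ and $0\le j\le\lceil\log_{1+\eps/3}n\rceil$. Run Theorem~\ref{thm:main} with accuracy $\eps/3$ for every combination, and collect the outputs. Some combination satisfies $\ell_i(B)\le L_i\le(1+\eps/3)\ell_i(B)$ for all $i$, and $(1+\eps/3)^2\le1+\eps$.
\end{proof}

\begin{corollary}[Exact matroid intersection]
Fix $d$ and $\eps$. Given rational weights $c_1,\dots,c_d\colon E\to[0,1]$ and targets $\tau_1,\dots,\tau_d$ that some common basis attains exactly, one can find in polynomial time a common basis $B$ with
$\tau_i-\eps(\rho-\tau_i)\le c_i(B)\le(1+\eps)\tau_i$ for all $i$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the $2d$ lengths $c_i$ and $1-c_i$, with budgets $\tau_i$ and $\rho-\tau_i$.
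\end{proof}

Because the exponent in Theorem~\ref{thm:main} is polynomial in $d$, we can also afford logarithmically many budgets. For costs $c$, let $c_B\in\R^E$ be the vector that equals $c$ on $B$ and is zero elsewhere.

\begin{corollary}[Minimum-norm common basis]
Let $c\colon E\to\Q_{\ge0}$, and let $f$ be a monotone symmetric norm on $\R^E$ given by a value oracle. A common basis minimizing $f(c_B)$ up to a factor of $1+\eps$ can be found in time $n^{\mathrm{poly}(\log n,1/\eps)}$ times a polynomial in the input size.
\end{corollary}
\begin{proof}
As in \cite{CS19}, we control the sums of the largest entries. For a nonnegative vector $v$, let
$\sigma_j(v)=\min_{\theta\ge0}\bigl(j\theta+\sum_e(v_e-\theta)_+\bigr)$, which is the sum of its $j$ largest entries. By Ky Fan's theorem \cite{Fan51}, if $\sigma_j(v)\le\sigma_j(v')$ for all $j$, then $f(v)\le f(v')$.

Let $B^*$ be optimal, guess its largest cost $\gamma$, and forbid all costlier elements by a zero budget. Let $\tilde c$ be zero on elements of cost at most $\eps\gamma/n$. On the other elements, obtain $\tilde c$ by rounding $c$ up to a number $\gamma(1+\eps)^{-i}$ with integer $i$. There are $O(\eps^{-1}\log(n/\eps))$ nonzero values of $\tilde c$. For each of them, guess how many elements of $B^*$ have this value, and impose that number as a budget.

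Theorem~\ref{thm:main} returns a common basis $B$ in which each count is at most $1+\eps$ times larger. The formula for $\sigma_j$ gives $\sigma_j(\tilde c_B)\le(1+\eps)\sigma_j(\tilde c_{B^*})$. Hence, for all $j\ge1$,
\[
\sigma_j(c_B)\le\sigma_j(\tilde c_B)+\eps\gamma\le(1+\eps)^2\sigma_j(c_{B^*})+\eps\gamma\le(1+4\eps)\sigma_j(c_{B^*}).
\]
We return the best basis over all guesses and rescale $\eps$.
\end{proof}

Finally, the dependence on $1/\eps$ cannot be made polynomial. The construction below is the sparse paving construction of H\"orsch, Imolay, Mizutani, Oki and Schwarcz \cite{HIMOS24}, read as an instance of \BCB; see also \cite{DKS24}.

\begin{proposition}
Let $k\ge1$, $d=2$ and $\eps=1/(k+1)$. Any algorithm that gives the guarantee of Theorem~\ref{thm:main} with probability at least $2/3$ makes at least $\frac13\binom{2k}{k}$ expected oracle queries on some instance with $4k$ elements.
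\end{proposition}
\begin{proof}
Let $E$ consist of $2k$ pairs, each with one red and one blue element. Let the bases of $M_2$ be the transversals of the pairs. Let $\ell_1$ and $\ell_2$ count the red and the blue elements, and put $L_1=L_2=k$. Every valid output belongs to the family $\mathcal H$ of transversals with exactly $k$ red elements.

Two members of $\mathcal H$ share at most $2k-2$ elements. So for every $\mathcal H'\subseteq\mathcal H$, the $2k$-sets outside $\mathcal H'$ are the bases of a sparse paving matroid, which we take as $M_1$. For $\mathcal H'=\mathcal H$ the algorithm must report infeasibility. For $\mathcal H'=\mathcal H\sm\{H\}$ it must output $H$. The two oracles differ only on $H$. Thus on the first instance each $H\in\mathcal H$ is queried with probability at least $1/3$.
\end{proof}

\section{Conclusion}
We have shown that the common bases of two arbitrary matroids admit a deterministic approximation scheme for any constant number of nonnegative minimization objectives, and that no fully polynomial scheme is possible. The algorithm alternates between trying to repair a near-basis and, when this fails, fixing whole slices of the ground set. The step that makes it work for general matroids is Lemma~\ref{lem:cand}, which determines an optimal choice inside a slice from a constant number of elements, whatever the solution looks like outside.

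Several questions remain. We have not optimized the exponent, and we do not know whether a running time of $f(d,\eps)\cdot\mathrm{poly}(n)$ is possible. Our scheme may exceed all budgets. For a single matroid one objective can be kept exactly \cite{GRSZ14}, and our proof does not achieve this for two. It also gives no multiplicative guarantee for objectives that are to be maximized. In both cases a weighted sum no longer bounds the length of a replacement, so Lemma~\ref{lem:weights} would need a substitute.

\end{document}
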